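\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,mathrsfs,hyperref}

\newcommand{\F}{\mathbb F_2}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Shv}{\operatorname{Shv}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\St}{\operatorname{St}}
\DeclareMathOperator{\colimit}{colim}

\title{A weakly infinite-dimensional compactum without property C}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\maketitle

\begin{abstract}
  We construct a weakly infinite-dimensional compact metrizable space that is not a C-space.
  The example is an $m$-C-space for every $m$, and more generally we show that property C cannot be tested on sequences of covers whose cardinalities obey any bound prescribed in advance.
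  The obstruction can be phrased in sheaf theory: we prove that compact C-spaces are hypercomplete for all compactly generated stable coefficients, whereas our space carries a nonzero derived sheaf of $\F$-vector spaces with vanishing stalks.
\end{abstract}

This note separates two classical ways of saying that an infinite-dimensional space is small. A compactum is \emph{weakly infinite-dimensional}, in the sense of Alexandroff, if for every sequence of pairs $(A_i,B_i)$ of disjoint closed subsets there are partitions $L_i$ between $A_i$ and $B_i$ with $\bigcap_iL_i=\varnothing$. It is a \emph{C-space}, in the sense of Haver \cite{haver} and Addis and Gresham \cite{addis-gresham}, if for every sequence of open covers $\mathscr U_i$ one can choose disjoint open families $\mathscr V_i$ refining $\mathscr U_i$ that together cover the space. The first condition is what remains of the second when only covers by two sets are allowed. Allowing covers by $m$ sets gives Fedorchuk's intermediate classes of \emph{$m$-C-spaces} \cite{fedorchuk-survey}. Countable-dimensional compacta have all of these properties, and so does Pol's weakly infinite-dimensional compactum that is not countable-dimensional \cite{pol}. The Hilbert cube has none of them.

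We will answer the following two questions, for which see \cite[\S~6.3]{engelking} and \cite{fedorchuk-survey,fedorchuk-questions}:
\begin{enumerate}[label=(\arabic*)]
\item Is every weakly infinite-dimensional compactum a C-space?
\item Is a compactum a C-space if it is an $m$-C-space for every $m$?
\end{enumerate}
The answer to both is no (Corollary~\ref{cor:main}). In fact, given any sequence $(k_i)$ of positive integers, we build a compactum that is not a C-space, although it satisfies the defining condition for all sequences of finite covers such that $|\mathscr U_i|\leq k_i$ for large $i$ (Theorem~\ref{thm:main}). A negative answer to (1) was announced by Borst in a preprint of 2005 \cite{borst}. We have not seen that preprint and know of no published proof. Nor do we know of any earlier answer to (2), whose negative solution contains that of (1).

Harr's description of the compact sheaves on a locally compact Hausdorff space \cite{harr} rests on the principle that a map out of a compact sheaf which vanishes in a filtered colimit, for instance at a stalk, already vanishes at a finite stage. Harr applies this principle to spaces that are assumed to be hypercomplete. Applied to the constant sheaf, it says something about the assumption itself: compact C-spaces are always hypercomplete (Proposition~\ref{prop:C-hypercomplete}), while a compactum with an infinite nonzero cup product of classes of degree one never is (Lemma~\ref{lem:telescope}). To build such a compactum, we start with a product of real projective spaces and delete countably many submanifolds, so as to dispose of all small covers, while using Steenrod squares to check that the cup product is not destroyed.

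The plan of forcing a dimension-theoretic property one instance at a time, while protecting a cohomology class, is that of Dranishnikov's infinite-dimensional compactum of finite cohomological dimension \cite{dranishnikov}. The constraint that a trivial normal bundle places on Steenrod squares is due to Thom \cite{thom}. The standard example of a non-hypercomplete compactum is the Hilbert cube \cite[Counterexample~6.5.4.8]{HTT}; our result shows that this phenomenon also occurs for spaces with no essential map to the Hilbert cube.

\subsection*{Notation and conventions}
A \emph{compactum} is a compact metrizable space. We write $[n]=\lbrace 1,\dots,n\rbrace$.

Cohomology means sheaf cohomology with coefficients in $\F$. For manifolds and their open subsets this is singular cohomology. For compact Hausdorff spaces it is \v Cech cohomology, which takes inverse limits to direct limits \cite[Thm~X.3.1]{eilenberg-steenrod}.

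Sheaves with values in an $\infty$-category $\mathcal E$ are understood as in \cite{HTT}, and $\Shv(X,\mathcal E)$ is the $\infty$-category that they form; see \cite{volpe} for the usual operations on them. We write $\Sph_X$ for the constant sheaf at the sphere spectrum. If $A\subseteq X$ is open or closed, then $\Sph_A$ also denotes the extension by zero to $X$ of the constant sheaf on $A$. Higher categories are used only in Section~\ref{sec:hypercomplete}.

Manifolds are smooth and second countable. A \emph{framed submanifold} is an embedded submanifold with trivial normal bundle. It need not be closed or connected, and it may be empty.

\section{C-spaces and hypercomplete spaces}\label{sec:hypercomplete}
We begin by fixing terminology for the covering properties that are to be compared.
\begin{defn}
  A sequence $(\mathscr U_i)_{i\geq 0}$ of open covers of a space $X$ is \emph{inessential} if there are families $\mathscr V_i$ of pairwise disjoint open sets, possibly empty, such that each member of $\mathscr V_i$ is contained in a member of $\mathscr U_i$ and $\bigcup_i\mathscr V_i$ covers $X$. The space $X$ is a \emph{C-space} if every sequence of open covers is inessential. It is an \emph{$m$-C-space} if this holds for sequences of covers with at most $m$ members each.
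\end{defn}
\begin{rmk}\label{rmk:closed}
  Let $X$ be compact Hausdorff and let $(\mathscr U_i)$ be inessential. By passing to a finite subcover of $\bigcup_i\mathscr V_i$ and then to a closed shrinking, we obtain closed sets $Z_0,\dots,Z_r$ covering $X$, where $Z_i$ is a finite disjoint union of closed sets that each lie in a member of $\mathscr U_i$.

  This shows that a compact $2$-C-space is weakly infinite-dimensional. Indeed, take $\mathscr U_i=\lbrace X\setminus A_i,X\setminus B_i\rbrace$. Then $Z_i$ is the disjoint union of closed sets $Z_i'\subseteq X\setminus B_i$ and $Z_i''\subseteq X\setminus A_i$. A partition $L_i$ between $A_i\cup Z_i'$ and $B_i\cup Z_i''$ misses $Z_i$, so $L_0\cap\dots\cap L_r=\varnothing$.
\end{rmk}
Following \cite[Def~1.2]{harr}, we call $X$ \emph{$\mathcal E$-hypercomplete} if equivalences in $\Shv(X,\mathcal E)$ can be detected on stalks. For stable $\mathcal E$ this says that a sheaf with vanishing stalks is zero. To the classes of such spaces listed in \cite[\S~1]{harr} we can add the following one. The argument is a stable relative of Uspenskij's selection theorem for C-spaces \cite{uspenskij}.
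\begin{prop}\label{prop:C-hypercomplete}
  A compact Hausdorff C-space $X$ is $\mathcal E$-hypercomplete for every compactly generated stable $\infty$-category $\mathcal E$.
\end{prop}
\begin{proof}
  Let $\mathscr F$ be a sheaf with vanishing stalks. Taking mapping spectra out of a compact object of $\mathcal E$ preserves sheaves and commutes with stalks, so we may assume that $\mathscr F$ is a sheaf of spectra. For open $U\subseteq X$, the spectrum $\mathscr F(U)$ is the limit of the spectra $\Gamma(X,\Sph_K\otimes\mathscr F)$ for $K\subseteq U$ compact \cite[Cor~7.1.5.6, Thm~7.3.4.9]{HTT}. All shifts of $\Sph_K\otimes\mathscr F$ again have vanishing stalks. It is therefore enough to show that every map $s\colon\Sph_X\to\mathscr F$ to a sheaf with vanishing stalks is null.

  The germ of $s$ at any point is null, so $s$ is null on some closed neighborhood of that point. Choose a finite family $\mathscr K_0$ of closed sets on which $s$ is null and whose interiors form an open cover $\mathscr U_0$ of $X$. Define $\varepsilon_0$ by the fiber sequence
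  $$
  \mathscr I_0\xrightarrow{\ \varepsilon_0\ }\Sph_X\longrightarrow\bigoplus_{K\in\mathscr K_0}\Sph_K.
  $$
  Then $s$ lifts to a section of $\mathscr I_0\otimes\mathscr F$. This sheaf too has vanishing stalks, so the step can be repeated indefinitely. We obtain families $\mathscr K_i$, covers $\mathscr U_i$ and maps $\varepsilon_i\colon\mathscr I_i\to\Sph_X$ such that, for every $r$, the map $s$ factors through
  $$
  \varepsilon_0\otimes\dots\otimes\varepsilon_r\otimes\mathrm{id}\colon
  \mathscr I_0\otimes\dots\otimes\mathscr I_r\otimes\mathscr F\to\mathscr F.
  $$

  As $X$ is a C-space, there are closed sets $Z_0,\dots,Z_r$ as in Remark~\ref{rmk:closed}. Each of the finitely many pieces of $Z_i$ lies in some member of $\mathscr K_i$. Projecting onto the corresponding summand over each piece, we see that $\Sph_X\to\bigoplus_{K\in\mathscr K_i}\Sph_K$ has a retraction over $Z_i$. Thus $\varepsilon_i$ is null on $Z_i$, and so it factors through $\Sph_{X\setminus Z_i}$. The tensor product of the sheaves $\Sph_{X\setminus Z_i}$ is zero because the $Z_i$ cover $X$. Hence $\varepsilon_0\otimes\dots\otimes\varepsilon_r$ is null, and so is $s$.
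\end{proof}
In the other direction, compactness of the constant sheaf provides an obstruction:
\begin{lem}\label{lem:telescope}
  Let $X$ be a compact Hausdorff space with classes $u_1,u_2,\ldots\in H^1(X)$ such that $u_1\cdots u_r\neq 0$ for every $r$. Then $X$ is not $\mathcal D(\F)$-hypercomplete. In particular, it is not a C-space.
\end{lem}
\begin{proof}
  Let $\mathbf 1\in\Shv(X,\mathcal D(\F))$ be the constant sheaf at $\F$, and consider
  $$
  \mathscr T=\colimit\big(\mathbf 1\xrightarrow{u_1}\mathbf 1[1]\xrightarrow{u_2}\mathbf 1[2]\xrightarrow{u_3}\cdots\big).
  $$
  On each stalk the transition maps are null for degree reasons, so the stalks of $\mathscr T$ vanish. The sheaf $\mathbf 1$ is compact, since $X$ is compact Hausdorff \cite[Lem~2.2]{harr}. If $\mathscr T$ were zero, then as in \cite[Lem~3.2]{harr} some composite $\mathbf 1\to\mathbf 1[r]$ would be null. But this composite is $u_1\cdots u_r$. The last claim follows from Proposition~\ref{prop:C-hypercomplete}.
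\end{proof}
\begin{rmk}
  The failure of property C can also be checked by hand. Let $\mathscr U_i$ be an open cover on whose members $u_{i+1}$ vanishes. Then $u_{i+1}$ vanishes on the union of any disjoint open family refining $\mathscr U_i$. If $r$ such unions covered $X$, the product of the corresponding $r$ classes would be zero.
\end{rmk}

\section{When does a cup product survive?}\label{sec:survive}
Say that a cohomology class of a manifold \emph{survives} on an open subset if its restriction to that subset is nonzero. We will show that deleting framed submanifolds of high codimension does little damage to the cohomology of a product of projective spaces.

For $x\in H^d(O)$, put
$$
\St(x)=\sum_{i=0}^d\Sq^i(x)\,t^{d-i}\in H^*(O)[t].
$$
By the Cartan formula $\St(xy)=\St(x)\St(y)$, and for $u$ of degree one we have $\St(u)=u(t+u)$.
\begin{lem}\label{lem:thom}
  Let $O$ be a manifold, and let $C\subseteq O$ be a closed subset that is contained in a framed submanifold of codimension $q$. If $x\in H^d(O)$ restricts to zero on $O\setminus C$, then $\St(x)$ is divisible by $t^q$.
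\end{lem}
\begin{proof}
  Let $G$ be the submanifold, and identify a tubular neighborhood of it with $G\times\R^q$. By excision,
  $$
  H^d(O,O\setminus C)\cong H^d\big((G,G\setminus C)\times(\R^q,\R^q\setminus 0)\big)\cong H^{d-q}(G,G\setminus C).
  $$
  The second isomorphism is given by the cross product with the generator of $H^q(\R^q,\R^q\setminus 0)$, so both isomorphisms commute with Steenrod squares. Hence $\Sq^i$ vanishes on $H^d(O,O\setminus C)$ for $i>d-q$. The class $x$ comes from this group.
\end{proof}
For the rest of the section, let $m_1,\dots,m_r$ be powers of $2$ and put
$$
M=\RP^{m_1}\times\dots\times\RP^{m_r},\qquad
H^*(M)=\F[u_1,\dots,u_r]/(u_1^{m_1+1},\dots,u_r^{m_r+1}).
$$
The next lemma says that one deletion at worst halves the exponents of a surviving monomial, and that it leaves the first few exponents untouched if the codimension is large.
\begin{lem}\label{lem:halve}
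  Let $O\subseteq M$ be open and let $j\in[r]$. Let $C\subseteq O$ be closed in $O$ and contained in a framed submanifold of codimension
  $$
  q>2(m_1+\dots+m_{j-1}).
  $$
  Consider monomials $y=\prod_{i<j}u_i^{e_i}$ and $z=\prod_{i\geq j}u_i^{e_i}$. If $yz^2$ survives on $O$, then $yz$ survives on $O\setminus C$.
\end{lem}
\begin{proof}
  Note that $e_i\leq m_i$ for all $i$, since $yz^2\neq 0$. Suppose that $yz$ restricts to zero on $O\setminus C$. By Lemma~\ref{lem:thom},
  $$
  yz\prod_{i<j}(t+u_i)^{e_i}\prod_{i\geq j}(t+u_i)^{e_i}\equiv 0\pmod{t^q}
  $$
  in $H^*(O)[t]$. Multiply this by $\prod_{i<j}(t+u_i)^{2m_i-e_i}$. As $2m_i$ is a power of $2$ that exceeds $m_i$, we have $(t+u_i)^{2m_i}=t^{2m_i}$. With $N=2(m_1+\dots+m_{j-1})$, it follows that
  $$
  t^N\,yz\prod_{i\geq j}(t+u_i)^{e_i}\equiv 0\pmod{t^q}.
  $$
  The coefficient of $t^N$ on the left is $yz^2$, and $N<q$. Thus $yz^2=0$ in $H^*(O)$, which is a contradiction.
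\end{proof}
We will need to delete several framed submanifolds, which may intersect and may accumulate on one another in an uncontrolled way. What matters is that the loss in the $j$th factor can be bounded without reference to the submanifolds of later levels.
\begin{prop}\label{prop:survive}
  Let $K_1,\dots,K_r$ and $q_1,\dots,q_r$ be positive integers such that
  $$
  q_j>2(m_1+\dots+m_{j-1})\quad\text{and}\quad m_j\geq 2^{2^{K_1+\dots+K_j}}
  $$
  for each $j\in[r]$. Let $\Sigma\subseteq M$ be a closed subset of the form
  $$
  \Sigma=\bigcup_{j\in[r]}\ \bigcup_{b\in[K_j]}G_{j,b},
  $$
  where $G_{j,b}$ is a framed submanifold of codimension $q_j$. Then $u_1\cdots u_r$ survives on $M\setminus\Sigma$.
\end{prop}
\begin{proof}
  Call $j$ the \emph{level} of $G_{j,b}$, and list these submanifolds in order of increasing level. They are locally closed, so Lemma~\ref{lem:reorder} gives a chain of closed sets
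  $$
  \varnothing=C_0\subseteq C_1\subseteq\dots\subseteq C_L=\Sigma
  $$
  in which each difference $C_p\setminus C_{p-1}$ is assigned to a submanifold that contains it, and the $s$th submanifold in the list is used $2^{s-1}$ times. Let $h_i(p)$ be the number of differences among the first $p$ that are assigned to a submanifold of level at most $i$. Then
  $$
  h_i(p)\leq 2^{K_1+\dots+K_i}-1,
  $$
  so $m_i/2^{h_i(p)}$ is a positive integer. We claim that
  $$
  \prod_{i=1}^ru_i^{m_i/2^{h_i(p)}}
  $$
  survives on $M\setminus C_p$.

  For $p=0$ this is the top class of $M$. For the inductive step, suppose that $C=C_p\setminus C_{p-1}$ is assigned to $G_{j,b}$. The set $C$ is closed in $O=M\setminus C_{p-1}$ and lies in the framed submanifold $G_{j,b}\cap O$. Moreover, $h_i(p)=h_i(p-1)$ for $i<j$ and $h_i(p)=h_i(p-1)+1$ for $i\geq j$. The claim for $p$ thus follows from the claim for $p-1$ by Lemma~\ref{lem:halve}.

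  For $p=L$ we get a multiple of $u_1\cdots u_r$ that survives on $M\setminus\Sigma$.
\end{proof}

\section{Can property C be tested on small covers?}
We can now prove our main result:
\begin{thm}\label{thm:main}
  Let $(k_i)_{i\geq 1}$ be any sequence of positive integers. There is a compactum $X$ with the following properties:
  \begin{enumerate}[label=(\roman*)]
  \item there are classes $u_1,u_2,\ldots\in H^1(X)$ with $u_1\cdots u_r\neq 0$ for every $r$; and
  \item a sequence $(\mathscr U_i)_{i\geq 0}$ of finite open covers of $X$ is inessential whenever $|\mathscr U_i|\leq k_i$ for all sufficiently large $i$.
  \end{enumerate}
\end{thm}
Each step of the construction takes care of finitely many covers. It cuts the space along level sets of functions adapted to these covers, deletes the points that lie on a cut for every one of the covers, and compactifies the result by adding new coordinates. All steps that belong to the same initial cover are carried out in distinct level sets of the same functions. This lets us treat their deletions together, as a bounded number of framed submanifolds.

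\subsection{Construction of the space}
Define positive integers recursively for $j\geq 1$ by
\begin{align*}
  n_j&=1+2(m_1+\dots+m_{j-1}), & \ell_j&=\max\lbrace j,k_1,\dots,k_{n_j}\rbrace,\\
  K_j&=j\cdot\ell_j^{\,n_j}, & m_j&=2^{2^{K_1+\dots+K_j}}.
\end{align*}
Put $P_j=\RP^{m_j}$ and $M_\tau=P_1\times\dots\times P_\tau$, with $M_0$ a point. Let
$$
R_j=\big(\lbrace 0\rbrace\times[j]\big)\cup\big([n_j]\times[\ell_j]\big).
$$
We regard $R_j$ as an array with rows $0,\dots,n_j$. The set $B_j=[j]\times[\ell_j]^{n_j}$ parametrizes the ways of choosing one entry in each row, and it has $K_j$ elements.

A \emph{task} is a pair $(j,a)$, where $j\geq 1$ and $a$ is a function from $R_j$ to the positive integers such that $a(0,b)=b$ for all $b\in[j]$. There are countably many tasks. Choose a sequence $(j_\tau,a_\tau)_{\tau\geq 1}$ in which every task appears, and such that $j_\tau$ and all values of $a_\tau$ are at most $\tau$. The last condition can be met by inserting the task $(1,a)$ with $a\equiv 1$ as often as necessary.

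Our space will be a closed subset of the compactum
$$
Y=\prod_{\tau\geq 1}\big(P_\tau\times[-1,1]^{R_{j_\tau}}\big).
$$
Let $Y_\tau$ be the product of the first $\tau$ factors. We view functions on $Y_\tau$ as functions on all later products and on $Y$. By the Stone--Weierstrass theorem, we can choose smooth functions
$$
f_a\colon Y_{a-1}\to[0,1],\qquad a=1,2,\dots,
$$
that are uniformly dense in the space of continuous functions $Y\to[0,1]$. Here we insert constant functions into a dense sequence, where needed, to ensure that $f_a$ depends only on the first $a-1$ factors.

We now construct open subsets $O_\tau\subseteq M_\tau$, together with smooth maps $s_\tau\colon O_\tau\to Y_\tau$ whose composite with the projection $Y_\tau\to M_\tau$ is the inclusion. For $\tau=0$ all three spaces are points. Suppose that $O_{\tau-1}$ and $s_{\tau-1}$ have been constructed, and abbreviate $j=j_\tau$ and $n=n_j$. Given numbers $c^\tau_{i,b}\in(\frac14,\frac34)$ for $(i,b)\in R_j$, put
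$$
h^\tau_{i,b}=f_{a_\tau(i,b)}-c^\tau_{i,b}\colon Y_{\tau-1}\to(-1,1).
$$
By Sard's theorem, almost every choice of these numbers satisfies the following conditions, and we fix one that does:
\begin{enumerate}[label=(\alph*)]
\item\label{it:regular} for every $\mathbf b=(b_0,\dots,b_n)\in B_j$, zero is a regular value of
  $$
  (h^\tau_{0,b_0},\dots,h^\tau_{n,b_n})\circ s_{\tau-1}\colon O_{\tau-1}\to\R^{n+1};
  $$
\item\label{it:fresh} each $c^\tau_{0,b}$ differs from all the numbers chosen at earlier steps.
\end{enumerate}
Let $S_{\tau,\mathbf b}\subseteq O_{\tau-1}$ be the zero set of the map in \ref{it:regular}. It is a framed submanifold of codimension $n+1$. Consider the function
$$
w=\sum_{i=0}^n\ \prod_b\,(h^\tau_{i,b})^2\colon Y_{\tau-1}\to\R,
$$
where the product runs over the entries of the $i$th row. The zero set of $w\circ s_{\tau-1}$ is exactly $\bigcup_{\mathbf b}S_{\tau,\mathbf b}$. We define
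$$
O_\tau=\Big(O_{\tau-1}\setminus\bigcup_{\mathbf b\in B_j}S_{\tau,\mathbf b}\Big)\times P_\tau,
\qquad
s_\tau(x,p)=(y,p,g^\tau),
$$
where $y=s_{\tau-1}(x)$ and $g^\tau\in[-1,1]^{R_j}$ has coordinates
$$
g^\tau_{i,b}=\frac{h^\tau_{i,b}(y)}{\sqrt{h^\tau_{i,b}(y)^2+w(y)}}.
$$

Let $X_\tau\subseteq Y_\tau$ be the closure of $s_\tau(O_\tau)$. The projection $Y_\tau\to Y_{\tau-1}$ carries $X_\tau$ into $X_{\tau-1}$, and we set
$$
X=\lim_\tau X_\tau\subseteq Y.
$$
This is a compactum. From now on we regard the $g^\tau_{i,b}$ as coordinate functions on $Y$.
\begin{lem}\label{lem:signs}
  For each $\tau\geq 1$ and each $x\in X$, the following hold:
  \begin{enumerate}[label=(\arabic*)]
  \item $g^\tau_{i,b}(x)\,h^\tau_{i,b}(x)\geq 0$ for all $(i,b)\in R_{j_\tau}$;
  \item there is a row $i$ such that $g^\tau_{i,b}(x)\neq 0$ for all entries $(i,b)$ of that row.
  \end{enumerate}
\end{lem}
\begin{proof}
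  Put $n=n_{j_\tau}$. The inequalities in (1) define a closed subset of $Y_\tau$ that contains $s_\tau(O_\tau)$, and so they hold on $X_\tau$.

  For (2), consider a point of $s_\tau(O_\tau)$. There one of the $n+1$ summands of $w$ is at least $w/(n+1)$, say the $i$th. All of its factors are at most $1$, so each of them satisfies $(h^\tau_{i,b})^2\geq w/(n+1)$. Hence
  $$
  (g^\tau_{i,b})^2\geq\frac1{n+2}\quad\text{for all entries $(i,b)$ of the $i$th row.}
  $$
  The existence of a row with this property is a closed condition on $Y_\tau$, so it too holds on $X_\tau$.
\end{proof}

\subsection{Proof of the theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
  `The cup product.' Let $u_i\in H^1(X)$ be the pullback of the generator of $H^1(P_i)$. We use the same name for its pullbacks to the other spaces that map to $P_i$.

  We first show that $u_1\cdots u_r$ survives on $O_r\subseteq M_r$ for every $r$. For $j\in[r]$ and $\mathbf b\in B_j$, put
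  $$
  G_{j,\mathbf b}=\bigcup_{\tau\leq r,\ j_\tau=j}S_{\tau,\mathbf b}\times P_\tau\times\dots\times P_r.
  $$
  Since $j_\tau\leq\tau$, the closed set $M_r\setminus O_r$ is the union of the sets $G_{j,\mathbf b}$.

  Each term of the union defining $G_{j,\mathbf b}$ is a framed submanifold of $M_r$ of codimension $n_j+1$. As $\tau\geq j$ for each of them, they all lie in the open set $O_{j-1}\times P_j\times\dots\times P_r$. Because $b_0\leq j$, the function $f_{b_0}\circ s_{j-1}$ is defined and continuous on this open set. On the term indexed by $\tau$ it takes the constant value $c^\tau_{0,b_0}$, and these finitely many values are distinct by \ref{it:fresh}. The terms therefore have pairwise disjoint open neighborhoods, so $G_{j,\mathbf b}$ is itself a framed submanifold of codimension $n_j+1$. By our choice of the constants, Proposition~\ref{prop:survive} applies with $q_j=n_j+1$, and it shows that $u_1\cdots u_r$ survives on $O_r$.

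  Suppose now that $u_1\cdots u_r=0$ in $H^*(X)$. By continuity of \v Cech cohomology, this product vanishes on $X_\tau$ for some $\tau\geq r$, and then so does $u_1\cdots u_\tau$. Pulling back along $s_\tau\colon O_\tau\to X_\tau$, we find that $u_1\cdots u_\tau$ vanishes on $O_\tau$. This contradicts what we have just shown, and (i) follows.

  `Small covers.' Call a finite set $T$ of positive integers \emph{adapted} to an open cover $\mathscr U$ of $X$ if the sets $X\cap\lbrace f_a>\frac34\rbrace$ for $a\in T$ cover $X$, and each set $X\cap\lbrace f_a\geq\frac14\rbrace$ with $a\in T$ lies in a member of $\mathscr U$. A finite open cover $\mathscr U$ has an adapted set with at most $|\mathscr U|$ elements. Indeed, choose a closed shrinking $(Z_U)_{U\in\mathscr U}$. For each $U$, take a continuous function $Y\to[0,1]$ that equals $1$ on $Z_U$ and $0$ on $X\setminus U$, and approximate it by some $f_a$ with error less than $\frac14$.

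  Let $(\mathscr U_i)$ be as in (ii), and choose a set $T_i$ adapted to $\mathscr U_i$ with $|T_i|\leq|\mathscr U_i|$ for each $i$. Pick $j$ so large that $T_0\subseteq[j]$ and $|\mathscr U_i|\leq\max\lbrace j,k_i\rbrace$ for all $i\geq 1$. Then $|T_i|\leq\ell_j$ for $1\leq i\leq n_j$. Consequently there is a step $\tau$ with $j_\tau=j$ such that, for each $0\leq i\leq n_j$, the values of $a_\tau$ on the $i$th row include $T_i$.

  For each choice $\epsilon=(\epsilon_b)$ of signs on the entries of the $i$th row, put
  $$
  V_{i,\epsilon}=\lbrace x\in X\mid\epsilon_b\,g^\tau_{i,b}(x)>0\text{ for all }b\rbrace.
  $$
  Let $\mathscr V_i$ consist of those $V_{i,\epsilon}$ that are nonempty, and let $\mathscr V_i$ be empty for $i>n_j$. The members of $\mathscr V_i$ are open and pairwise disjoint, and $\bigcup_i\mathscr V_i$ covers $X$ by Lemma~\ref{lem:signs}(2).

  Finally, we check that $\mathscr V_i$ refines $\mathscr U_i$. Pick $x\in V_{i,\epsilon}$. There is an entry $(i,b)$ such that $a=a_\tau(i,b)$ belongs to $T_i$ and $f_a(x)>\frac34$. Then $h^\tau_{i,b}(x)>0$, so $g^\tau_{i,b}(x)\geq 0$ by Lemma~\ref{lem:signs}(1), and hence $\epsilon_b=+1$. Thus $g^\tau_{i,b}>0$ on all of $V_{i,\epsilon}$. A second application of Lemma~\ref{lem:signs}(1) gives $f_a\geq c^\tau_{i,b}>\frac14$ on $V_{i,\epsilon}$. Since $T_i$ is adapted to $\mathscr U_i$, the set $V_{i,\epsilon}$ lies in a member of $\mathscr U_i$.
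\end{proof}

\subsection{Weakly infinite-dimensional compacta}
The answers to the two questions of the introduction are a special case:
\begin{cor}\label{cor:main}
  There is a compactum $X$ that is weakly infinite-dimensional, and indeed an $m$-C-space for every $m$, but which is neither a C-space nor $\mathcal D(\F)$-hypercomplete.
\end{cor}
\begin{proof}
  Apply Theorem~\ref{thm:main} with $k_i=i$. Every sequence of covers of bounded cardinality satisfies the hypothesis of (ii), so $X$ is an $m$-C-space for all $m$. It is weakly infinite-dimensional by Remark~\ref{rmk:closed}. The remaining claims follow from (i) and Lemma~\ref{lem:telescope}.
\end{proof}
In particular, the hypercompleteness assumption in \cite[Thm~2.3]{harr} holds automatically for compact C-spaces, but not for weakly infinite-dimensional compacta.
\begin{rmk}
  It is essential to our argument that the dimensions $m_i$ are unbounded, since the $i$th exponent is halved more and more often as $i$ grows. We therefore do not decide whether every weakly infinite-dimensional compactum is a $3$-C-space.
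\end{rmk}

\appendix
\section{Reordering locally closed sets}
This appendix contains the point-set lemma needed for Proposition~\ref{prop:survive}. Its purpose is to make the number of times a set is used depend only on the position of that set in the list, and not on the length of the list.
\begin{lem}\label{lem:reorder}
  Let $E$ be a topological space that is covered by locally closed subsets $G_1,\dots,G_N$. Then there is a chain of closed subsets
  $$
  \varnothing=C_0\subseteq C_1\subseteq\dots\subseteq C_L=E
  $$
  and a function $\lambda\colon[L]\to[N]$ such that $C_p\setminus C_{p-1}\subseteq G_{\lambda(p)}$ for every $p$, and $\lambda$ takes the value $s$ exactly $2^{s-1}$ times.
\end{lem}
\begin{proof}
  We argue by induction on $N$. If $N=0$, then $E$ is empty and we take $L=0$. For $N\geq 1$, let $\overline G_1$ be the closure of $G_1$, and put
  $$
  E'=\overline G_1\setminus G_1,\qquad E''=E\setminus\overline G_1.
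  $$
  The set $E''$ is open, and $E'$ is closed because $G_1$ is locally closed. Each of them is covered by its intersections with $G_2,\dots,G_N$. By induction they carry chains $(C'_p)$ and $(C''_p)$ in which $G_s$ is used $2^{s-2}$ times for each $s\geq 2$. Now form the chain
  $$
  \varnothing=C'_0\subseteq C'_1\subseteq\dots\subseteq E'\subseteq\overline G_1\subseteq\overline G_1\cup C''_1\subseteq\dots\subseteq\overline G_1\cup E''=E.
  $$
  The sets $C'_p$ are closed in $E$ since $E'$ is closed. The sets $\overline G_1\cup C''_p$ are closed since their complements are open in $E''$. The middle difference $\overline G_1\setminus E'$ is $G_1$, which is thus used once, and each $G_s$ with $s\geq 2$ is used $2\cdot 2^{s-2}$ times.
\end{proof}

\end{document}
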